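\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amssymb,mathtools,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{claim}{Claim}[theorem]
\newenvironment{subproof}{\begin{proof}[Subproof]}{\end{proof}}
\newcommand{\G}{\mathcal G}
\newcommand{\erh}{Erd\H{o}s--Hajnal}
\newcommand{\eps}{\varepsilon}
\DeclarePairedDelimiter\abs{\lvert}{\rvert}
\DeclarePairedDelimiter\ceil{\lceil}{\rceil}
\DeclarePairedDelimiter\floor{\lfloor}{\rfloor}

\title{Chains, weak niceness, and the Erd\H{o}s--Hajnal conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A \emph{chain} is a graph that can be built one vertex at a time, so that each new vertex is adjacent either to the previous vertex only, or to all earlier vertices except the previous one. We prove the \erh{} conjecture for every chain. This contains the recent theorem for paths, and gives infinitely many new prime graphs that satisfy the conjecture. The main step applies to all graphs: we show that a graph satisfies the conjecture if and only if it is ``weakly nice'', which settles a question of Nguyen, Scott and Seymour.
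\end{abstract}

\maketitle

\section{Introduction}

Graphs in this paper are finite and simple, and $\abs G$ is the number of vertices of $G$. A \emph{copy} of $H$ in $G$ is an isomorphism from $H$ onto an induced subgraph of $G$, and $G$ is \emph{$H$-free} if there is none. We write $\hom(G)$ for the largest size of a clique or stable set of $G$. A class $\G$ of graphs has the \emph{\erh{} property} if there is $c>0$ with $\hom(G)\ge\abs G^c$ for all $G\in\G$; a graph $H$ has the property if the class of $H$-free graphs has it. Erd\H{o}s and Hajnal~\cite{eh77,eh89} proposed:

\begin{conjecture}\label{conj:eh}
Every graph has the \erh{} property.
\end{conjecture}

The property is invariant under complementation, and Alon, Pach and Solymosi~\cite{aps} showed that it is preserved by vertex-substitution. So the problem concerns \emph{prime} graphs, those that cannot be made from smaller graphs by substitution. Beyond four vertices, it has been verified for the following graphs and their complements:
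\begin{itemize}
\item the bull~\cite{bull}, the five-cycle~\cite{c5}, and the five-vertex path $P_5$, the last by Nguyen, Scott and Seymour~\cite{nss7};
\item the graphs in which each prime induced subgraph $F$ with $\abs F\ge3$ has vertices of degrees $1$ and $\abs F-2$~\cite{nss4};
\item the six-vertex graphs called E and the bird~\cite{hjz}, and one further six-vertex graph~\cite{tn};
\item all paths, by Huang, Zhou and Zhou~\cite{hzz} and independently by Nguyen~\cite{nguyen}, who also reports a proof by a team at Google;
\item the graphs $S_{1,2,t}$ and $S'_{1,2,t}$, by Nguyen~\cite{nguyen}. Here $S_{1,2,t}$ is the union of three paths $r\text-q$, $r\text-p_1\text-p_2$ and $r\text-z_1\text-\cdots\text-z_t$, and $S'_{1,2,t}$ is obtained from it by adding the edge $p_1q$. These include the bull, E and the bird.
\end{itemize}

Let us call $H$ a \emph{chain} if its vertices can be listed as $v_1,\ldots,v_h$ so that, for $2\le j\le h$, the vertex $v_{j-1}$ is either the only neighbour or the only nonneighbour of $v_j$ in $\{v_1,\ldots,v_{j-1}\}$. The term is from Chudnovsky, Kim, Oum and Seymour~\cite{ckos}, where chains arise as one of the unavoidable induced subgraphs of large prime graphs. We prove:

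\begin{theorem}\label{thm:chain}
Every chain has the \erh{} property.
\end{theorem}

Paths and their complements are chains, and so are $S_{1,2,t}$ and $S'_{1,2,t}$ (use the order $q,p_1,p_2,r,z_1,\ldots,z_t$). But in a chain the choice between the two rules is free at every vertex. For a simple example that is not in the list above, take the complement of a path with at least five vertices, and attach a path with at least two edges at one of its two ends. This graph $H$ is a prime chain with at least seven vertices; it has an induced four-cycle, and it has no vertex of degree $\abs H-2$.

Theorem~\ref{thm:chain} is a consequence of a general result, for which we need some more terminology. A class is \emph{hereditary} if it is closed under isomorphism and taking induced subgraphs, and \emph{proper} if it omits some graph. A class $\G$ is \emph{weakly nice} if there is $d\ge1$ such that, for every integer $k\ge2$, every $G\in\G$ with $\abs G\ge k^d$ has $k$ disjoint vertex sets of size at least $\abs G/k^d$, with the edge density between any two of them at most $1/k$ or at least $1-1/k$. A graph $H$ is \emph{weakly nice} if the class of $H$-free graphs is. Up to the choice of constants this is the definition of~\cite[Section 3]{nss7}, and it is essentially what is called purity in~\cite{nguyen}.

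Weak niceness says nothing about which pairs of sets are dense and which are sparse. It was known to imply $\hom(G)\ge2^{(\log\abs G)^{1-o(1)}}$ (see~\cite{fps,nss7}). We show that it gives a polynomial bound.

\begin{theorem}\label{thm:main}
Every weakly nice proper hereditary class has the \erh{} property.
\end{theorem}

A graph $G$ is \emph{$\eps$-sparse} if all its degrees are at most $\eps\abs G$, and \emph{$\eps$-restricted} if $G$ or its complement is $\eps$-sparse. We shall use a theorem of R\"odl~\cite{rodl}:

\begin{theorem}\label{thm:rodl}
Given a graph $H$ and $\eps\in(0,\frac12)$, there is $\delta>0$ such that each $H$-free graph $G$ contains an $\eps$-restricted induced subgraph on at least $\delta\abs G$ vertices.
\end{theorem}

If one can always take $\delta=\eps^d$, with $d$ depending only on $H$, then $H$ has the \emph{polynomial R\"odl property}. The main theorem of~\cite{nss7} is that $P_5$ has this property. That paper leaves open whether the property is equivalent to weak niceness, and we can answer this.

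\begin{corollary}\label{cor:equiv}
For every graph $H$, the following are equivalent: $H$ is weakly nice; $H$ has the \erh{} property; $H$ has the polynomial R\"odl property. All three hold when $H$ is a chain.
\end{corollary}

Thus Conjecture~\ref{conj:eh} is equivalent to the statement that every graph is weakly nice. We have not proved that statement, even for trees: for instance, the claw with each edge subdivided once is not a chain, and our method does not reach it. Nor do we obtain anything about chromatic number, where a polynomial bound is known for $P_5$-free graphs~\cite{chi}.

\section{Some definitions}

We write $[k]=\{1,\ldots,k\}$. Let $A,B$ be disjoint nonempty vertex sets in a graph $G$. We say that $A$ is \emph{complete} to $B$ if all edges between them are present, and \emph{anticomplete} to $B$ if none are. Their \emph{edge density} is the number of edges between them divided by $\abs A\abs B$. A vertex \emph{distinguishes} two other vertices if it is adjacent to exactly one of them.

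A \emph{blockade} is a sequence $(B_1,\ldots,B_\ell)$ of disjoint nonempty vertex sets, its \emph{blocks}. It is a \emph{$(k,w)$-blockade} if $\ell\ge k$ and every block has size at least $w$. It is \emph{complete} (\emph{anticomplete}) if every two blocks are complete (anticomplete) to each other. It is \emph{weakly $\eps$-pure} if the edge density between every two blocks is at most $\eps$ or at least $1-\eps$. So weak niceness asks for weakly $(1/k)$-pure $(k,\abs G/k^d)$-blockades.

To \emph{substitute} $S$ for a vertex $u$ of $R$ is to replace $u$ by a copy of $S$, all of whose vertices are joined to the neighbours of $u$. We write $R[S]$ for the result of substituting $S$ for every vertex of $R$, and call these $\abs R$ copies of $S$ its \emph{fibres}. The \emph{powers} of $R$ are $R^1=R$ and $R^{t+1}=R[R^t]$. The operation is associative, so a power of a power of $R$ is a power of $R$.

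\section{Outline of the proof}\label{sec:outline}

There are two independent parts. The first is:

\begin{lemma}\label{lem:nice}
Every chain is weakly nice.
\end{lemma}

To prove this, we cut an $H$-free graph into $k$ blocks and look at how the vertices of each block are joined to the other blocks. If they can be grouped into a few clusters with nearly equal neighbourhoods, then one cluster from each block gives the blockade we want. If not, we find a new blockade inside one block, such that for every \emph{ordered} pair of new blocks some outside vertex is complete to the first and anticomplete to the second. Such a vertex can play the last vertex of the chain, under either rule. So a shorter chain is forbidden in the new blockade, and we repeat. Shortening the forbidden graph one vertex at a time goes back to Gy\'arf\'as~\cite{gyarfas}, and a version with blockades is used for paths in~\cite{nguyen}. The separation in both directions, in Lemma~\ref{lem:separate}, is what allows us to treat all chains.

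The second part is Theorem~\ref{thm:main}. It starts from an argument of~\cite{nss6,nss7}. Take a long, nearly pure blockade in a sparse graph, and let $J$ be the graph that records which pairs of blocks are dense. If some block is anticomplete to most of the graph, we have made progress. Otherwise some vertex $u$ has, in each of many blocks, at least one neighbour and many nonneighbours. We can choose the nonneighbours to behave as $J$ predicts, but we have no control over the edges among the neighbours. This leads to the following definition.

A \emph{lift} of a graph $J$ is a graph with two vertices $x0,x1$ for each $x\in V(J)$, the \emph{children} of $x$, and one more vertex, the \emph{apex}, such that:
\begin{itemize}
\item for all distinct $x,y\in V(J)$ and all $\alpha,\beta\in\{0,1\}$ that are not both $1$, the vertices $x\alpha,y\beta$ are adjacent if and only if $xy\in E(J)$; and
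\item the apex distinguishes $x0,x1$ for every $x\in V(J)$.
\end{itemize}
Nothing is required of the pairs $x1,y1$ or the pairs $x0,x1$. This is a relaxation of the ``two-labeled lifts'' of Huang, Zhou and Zhou~\cite{hzz}.

For a hereditary class $\G$, its \emph{derived class} $\G'$ consists of the graphs that have a lift in $\G$. It is hereditary, and $\G'\subseteq\G$ because the vertices $x0$ induce a copy of $J$. Let $\G^{(0)}=\G$ and $\G^{(s+1)}=(\G^{(s)})'$. The iterative sparsification method of~\cite{nss4,nss6,nss7} gives:

\begin{lemma}\label{lem:descend}
Let $\G$ be a weakly nice proper hereditary class. If $\G'$ has the \erh{} property, then so does $\G$.
\end{lemma}

For paths, it is shown in~\cite{hzz} that one lift (of their more restricted kind) of a suitable graph already contains the forbidden path. That argument uses the special shape of a path. Our main new idea is to lift many times, and this works for every graph.

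\begin{lemma}\label{lem:tower}
Let $H$ be a graph with $\abs H\ge2$, and let $v\in V(H)$. There are a power $Q$ of $H\setminus v$ and an integer $m\ge 1$ such that, for every hereditary class $\G$ of $H$-free graphs, all graphs in $\G^{(m)}$ are $Q$-free.
\end{lemma}

The reason is that the uncontrolled pairs help us whichever way they behave. If they follow $J$ on some copy of $H\setminus v$, then the apex extends that copy to $H$. If they keep departing from $J$, then each departure lets us change one adjacency while preserving the others, and after enough changes we obtain $H$.

\section{Preliminaries}

We need the theorem of Alon, Pach and Solymosi~\cite{aps} inside a hereditary class. Their proof applies, and we recall it.

\begin{lemma}\label{lem:aps}
Let $\G$ be a hereditary class and $R,S$ nonnull graphs. Suppose that the $R$-free members of $\G$, and the $S$-free members of $\G$, each form a class with the \erh{} property. If $T$ is obtained by substituting $S$ for a vertex $u$ of $R$, then the $T$-free members of $\G$ form a class with the \erh{} property.
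\end{lemma}

\begin{proof}
Let $c>0$ be an exponent that works for both classes, and let $\rho=\abs R$. Let $G\in\G$ be $T$-free, with $n\ge2$ vertices, and let $s$ be the least integer with $s^c>\hom(G)$. Every set of $s$ vertices of $G$ includes a copy of $R$ and a copy of $S$.

Suppose that $n\ge s^{\rho+1}$. Double counting gives at least $\binom n\rho/\binom s\rho\ge(n/s)^\rho$ copies of $R$. So some copy of $R\setminus u$ extends to a copy of $R$ in at least $n/s^\rho\ge s$ ways. The possible images of $u$ then include a copy of $S$, and $G$ contains $T$, a contradiction. Hence $n<s^{\rho+1}$, where $s\le2\hom(G)^{1/c}\le\hom(G)^{1+1/c}$. This proves Lemma~\ref{lem:aps}.
\end{proof}

The next lemma is a Ramsey property of powers. The observation that begins its proof also appears in~\cite{hzz}.

\begin{lemma}\label{lem:ramsey}
For every nonnull graph $R$ and integer $r\ge1$, there is a power $Q$ of $R$ with the following property. For every graph $\Phi$ with vertex set $V(Q)$, either $\Phi$ has a clique of size $r$, or some copy of $R$ in $Q$ has a vertex set that is stable in $\Phi$.
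\end{lemma}

\begin{proof}
First observe that if $S$ is nonnull and $V(S^t)$ is the union of $t$ sets, then one of them includes a copy of $S$. This is clear for $t=1$. For $t\ge 2$, either the last set meets every fibre of $S[S^{t-1}]$, and so includes a copy of $S$, or some fibre is covered by the other $t-1$ sets and induction applies.

Now we use induction on $r$; for $r=1$ take $Q=R$. Let $S$ be a power of $R$ that works for $r$, let $\rho=\abs R$, and let $Q=R[S^\rho]$. We claim that $Q$ works for $r+1$. Let $\Phi$ be given. If the $\Phi$-neighbourhood of some vertex includes a copy of $S$ in $Q$, we are done by the choice of $S$. Otherwise, by the observation, no fibre of $Q$ is covered by $\rho$ or fewer $\Phi$-neighbourhoods. So we can greedily choose one vertex from each fibre, pairwise nonadjacent in $\Phi$, and these induce $R$ in $Q$. This proves Lemma~\ref{lem:ramsey}.
\end{proof}

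\section{Using a chain}

In this section we prove Lemma~\ref{lem:nice}. Let $A,B$ be disjoint nonempty vertex sets in a graph. A nonempty set $C\subseteq B$ is a \emph{$\delta$-cluster over $A$} if every two of its vertices are distinguished by at most $\delta\abs A$ vertices of $A$. A blockade $(C_1,\ldots,C_\ell)$ in $B$ is \emph{separated by $A$} if, for every ordered pair $(i,j)$ with $i\ne j$, some vertex of $A$ is complete to $C_i$ and anticomplete to $C_j$.

\begin{lemma}\label{lem:separate}
Let $n\ge64$ be an integer, and let $A,B$ be disjoint nonempty vertex sets in a graph. Then either:
\begin{itemize}
\item $B$ includes a $(1/n)$-cluster over $A$ of size at least $n^{-6}\abs B$; or
\item $B$ includes an $(n,n^{-9}\abs B)$-blockade separated by $A$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\mu=n^{-6}$ and $s=n^2$. Call $b,b'\in B$ (possibly equal) \emph{close} if at most $\abs A/(2n)$ vertices of $A$ distinguish them. The vertices close to a given vertex form a $(1/n)$-cluster over $A$. So we may assume that fewer than $\mu\abs B^2$ ordered pairs are close.

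Choose $a_1,\ldots,a_s\in A$ uniformly and independently. If $b,b'$ are not close, the probability that no $a_i$ distinguishes them is at most $(1-\frac1{2n})^s\le e^{-n/2}\le\mu$, as $n\ge64$. Hence we can fix $a_1,\ldots,a_s$ so that at most $2\mu\abs B^2$ ordered pairs of vertices of $B$ are distinguished by none of them.

For $0\le t\le s$, partition $B$ into nonempty \emph{$t$-cells} according to adjacency to $a_1,\ldots,a_t$. Let $U_t$ be the union of the $t$-cells of size at least $4\mu\abs B$. Then $B=U_0\supseteq U_1\supseteq\cdots\supseteq U_s$. Also $\abs{U_s}\cdot4\mu\abs B\le2\mu\abs B^2$, so $\abs{U_s}\le\abs B/2$. Thus there is $t\in[s]$ with
\[\abs{U_{t-1}\setminus U_t}\ge\frac{\abs B}{2s}.\]
The set $U_{t-1}\setminus U_t$ is a union of $t$-cells, each of size less than $4\mu\abs B$. There are at most $1/(2\mu)$ of these cells, since $U_{t-1}$ consists of at most $1/(4\mu)$ $(t-1)$-cells and each splits into at most two $t$-cells. So those of size less than $\mu\abs B/(2s)$ cover at most $\abs B/(4s)$ vertices. Consequently at least $1/(16s\mu)$ of them have size at least $\mu\abs B/(2s)\ge n^{-9}\abs B$.

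For a $t$-cell $C$, let $I_C$ be the set of $i\in[t]$ such that $a_i$ is complete to $C$; for the other $i\in[t]$, $a_i$ is anticomplete to $C$. There are at most $s+1\le2s$ possible values of $\abs{I_C}$. So among the cells just found, at least
\[\frac1{32s^2\mu}=\frac{n^2}{32}\ge n\]
have the same value. For distinct cells $C,D$ among these, $I_C$ and $I_D$ are distinct sets of equal size, and so $I_C\setminus I_D\ne\emptyset$. Thus these cells form a blockade separated by $A$. This proves Lemma~\ref{lem:separate}.
\end{proof}

Clusters give nearly pure pairs by the averaging argument used for graphs of bounded VC-dimension in~\cite{ls,fps}.

\begin{lemma}\label{lem:clusters}
Let $k\ge2$ and $\delta,w>0$. Let $(B_1,\ldots,B_k)$ be a blockade in $G$ with blocks of equal size, and let $A_i=\bigcup_{j\ne i}B_j$. Suppose that for each $i$, every subset of $B_i$ of size more than $\abs{B_i}/2$ includes a $\delta$-cluster over $A_i$ of size at least $w$. Then $G$ has a weakly $2k^3\delta$-pure $(k,w)$-blockade.
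\end{lemma}

\begin{proof}
In each $B_i$, greedily choose disjoint $\delta$-clusters over $A_i$, each of size at least $w$, whose union $D_i$ has size at least $\abs{B_i}/2$. Independently for each $i$, pick one of these clusters, $C_i$, with probability proportional to its size; and then pick $x_i,x_i'\in C_i$ uniformly and independently. Each of $x_i,x_i'$ is uniformly distributed on $D_i$.

Let $i\ne j$. The probability that $x_j$ distinguishes $x_i,x_i'$ is at most $\delta\abs{A_i}/\abs{D_j}\le2k\delta$. The same bound holds for the probability that $x_i'$ distinguishes $x_j,x_j'$. So the probability that exactly one of $x_ix_j$ and $x_i'x_j'$ is an edge is at most $4k\delta$. Conditional on $C_i,C_j$, this probability is $2p_{ij}(1-p_{ij})\ge\min(p_{ij},1-p_{ij})$, where $p_{ij}$ is the edge density between $C_i$ and $C_j$. Hence
\[\mathbb E\sum_{i<j}\min(p_{ij},1-p_{ij})\le\binom k2\cdot4k\delta\le2k^3\delta,\]
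and some choice of $(C_1,\ldots,C_k)$ is as required. This proves Lemma~\ref{lem:clusters}.
\end{proof}

Now fix a chain $H$ with $h\ge2$ vertices, listed as $v_1,\ldots,v_h$ as in the definition, and let $H_j=H[\{v_1,\ldots,v_j\}]$. For $2\le j\le h$, call a blockade \emph{$j$-free} if no copy of $H_j$ maps $v_1,\ldots,v_{j-1}$ into one block and $v_j$ into another.

\begin{lemma}\label{lem:peel}
Let $2\le j\le h$, let $k\ge2$ be an integer, and let $w>0$. If a graph $G$ has a $j$-free $(k,w)$-blockade, then it has a weakly $(1/k)$-pure $(k,k^{-55(j-2)}w)$-blockade.
\end{lemma}

\begin{proof}
We use induction on $j$. A $2$-free blockade is complete or anticomplete, so let $j\ge3$. By discarding blocks and vertices, we may assume that the blockade is $(B_1,\ldots,B_k)$, with all blocks of size $\ceil w$. Let $A_i=\bigcup_{i'\ne i}B_{i'}$ and $n=k^6\ge64$.

Suppose first that some $B_i$ includes an $(n,k^{-55}w)$-blockade $(C_1,\ldots,C_\ell)$ separated by $A_i$. We claim that it is $(j-1)$-free. If not, some copy of $H_{j-1}$ maps $v_{j-1}$ into $C_p$ and the other vertices into $C_q$, where $p\ne q$. If $v_{j-1}$ is the only neighbour of $v_j$ in $H_j$, choose $a\in A_i$ complete to $C_p$ and anticomplete to $C_q$. Otherwise $v_{j-1}$ is its only nonneighbour, and we choose $a\in A_i$ complete to $C_q$ and anticomplete to $C_p$. Mapping $v_j$ to $a$ gives a copy of $H_j$, contradicting that $(B_1,\ldots,B_k)$ is $j$-free. So the claim holds, and since $n\ge k$, the result follows from the inductive hypothesis.

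We may therefore assume that there is no such blockade. Since $n^{-9}/2\ge k^{-55}$, Lemma~\ref{lem:separate} implies that for each $i$, every subset of $B_i$ of size more than $\abs{B_i}/2$ includes a $(1/n)$-cluster over $A_i$ of size at least $k^{-55}w$. As $2k^3/n\le1/k$, Lemma~\ref{lem:clusters} gives a weakly $(1/k)$-pure $(k,k^{-55}w)$-blockade. This proves Lemma~\ref{lem:peel}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:nice}]
Let $H$ be a chain with $h$ vertices; we may assume that $h\ge2$. Let $k\ge2$, and let $G$ be $H$-free with $\abs G\ge k^{55h}$. Choose $k$ disjoint vertex sets of size $\floor{\abs G/k}\ge\abs G/k^2$. They form an $h$-free blockade, so Lemma~\ref{lem:peel} gives a weakly $(1/k)$-pure $(k,\abs G/k^{55h})$-blockade. This proves Lemma~\ref{lem:nice}.
\end{proof}

\section{Using a lift}

In this section we prove Lemma~\ref{lem:descend}. Throughout, $\G$ is a proper hereditary class that is weakly nice with constant $d$, and $c>0$ is such that $\hom(J)\ge\abs J^c$ for all $J\in\G'$.

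Let $(B_1,\ldots,B_\ell)$ be a blockade in $G$, and let $J$ be a graph on $[\ell]$. A pair $\{x,y\}$ with $x\in B_i$, $y\in B_j$ and $i\ne j$ is \emph{wrong} if exactly one of $xy\in E(G)$ and $ij\in E(J)$ holds. We begin by cleaning the blockade given by weak niceness.

\begin{lemma}\label{lem:clean}
Let $\ell\ge2$ be an integer, and let $G\in\G$ with $\abs G\ge\ell^{7d}$. There are a blockade $(B_1,\ldots,B_\ell)$ in $G$, with all blocks of the same size $w\ge\abs G/\ell^{8d}$, and a graph $J$ on $[\ell]$, such that every vertex is in at most $w/(4\ell)$ wrong pairs.
\end{lemma}

\begin{proof}
Weak niceness, with $k=\ell^7$, gives a weakly $\ell^{-7}$-pure blockade $(A_1,\ldots,A_\ell)$ with blocks of size at least $n:=\ceil{\abs G/\ell^{7d}}$. Let $ij\in E(J)$ if the edge density between $A_i,A_j$ is more than $1/2$. Choose $X_i\subseteq A_i$ of size $n$, uniformly and independently. The expected number of wrong pairs in $(X_1,\ldots,X_\ell)$ is at most $\binom\ell2\ell^{-7}n^2\le n^2/(2\ell^5)$; fix a choice with no more than this. In each $X_i$, at least half of the vertices are in at most $n/\ell^5$ of these wrong pairs. Let $B_i$ consist of $w:=\ceil{n/2}$ such vertices. Then $w\ge\abs G/\ell^{8d}$, and $n/\ell^5\le2w/\ell^5\le w/(4\ell)$. This proves Lemma~\ref{lem:clean}.
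\end{proof}

Next comes the sparsification step.

\begin{lemma}\label{lem:step}
There is $a\ge1$ such that for every integer $k\ge64$ and every nonnull $(1/k)$-restricted $G\in\G$, either:
\begin{itemize}
\item $G$ has a $(1/k^2)$-restricted induced subgraph with at least $\abs G/k^a$ vertices; or
\item $G$ has a complete or anticomplete $(k/8,\abs G/k^a)$-blockade.
\end{itemize}
\end{lemma}

\begin{proof}
Let $q=1+\ceil{3/c}$, $a=8dq+1$ and $\ell=k^q$. The complement of a lift of $J$ is a lift of the complement of $J$. So the class of complements of members of $\G$ satisfies our assumptions with the same $c$ and $d$, and we may assume that $G$ is $(1/k)$-sparse. Suppose that the first outcome fails. Then $\abs G>k^a$, since otherwise a single vertex would do.

\begin{claim}\label{claim:block}
Every induced subgraph $F$ of $G$ with $\abs F\ge\abs G/2$ has a vertex set $X$ with $\abs X\ge\abs G/k^a$, such that at most $4\abs G/k$ vertices of $F$ belong to $X$ or have a neighbour in $X$.
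\end{claim}

\begin{subproof}
Since $\abs F\ge\ell^{8d}$, we can apply Lemma~\ref{lem:clean} to $F$, obtaining $(B_1,\ldots,B_\ell)$, $w$ and $J$. Note that $\abs G/k^a\le w\le\abs F/\ell\le\abs G/k$. For $u\in V(F)$, let $I(u)$ be the set of $i\in[\ell]$ such that $u\notin B_i$ and $u$ has at least one and at most $w/2$ neighbours in $B_i$.

We show that $J[I(u)]\in\G'$. For each $i\in I(u)$, choose a neighbour $y_i\in B_i$ of $u$. Then, for each $i\in I(u)$ in turn, choose a nonneighbour $x_i\in B_i$ of $u$ that forms no wrong pair with any vertex chosen so far. This is possible: there are at least $w/2$ nonneighbours, and fewer than $2\ell$ vertices have been chosen, each ruling out at most $w/(4\ell)$ of them. The chosen vertices and $u$ induce a lift of $J[I(u)]$, with $i0=x_i$, $i1=y_i$ and apex $u$, as required.

Suppose that $\abs{I(u)}\ge\ell/k$ for some $u$. Then $J$ has a clique or stable set $K$ with $\abs K\ge(\ell/k)^c\ge k^3\ge2k^2$. Let $S=\bigcup_{i\in K}B_i$. In $G[S]$ if $K$ is stable, and in its complement if $K$ is a clique, every degree is at most
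\[w+\frac w{4\ell}\le\frac{2\abs S}{\abs K}\le\frac{\abs S}{k^2}.\]
Since $\abs S\ge w$, the first outcome of the lemma holds, a contradiction.

So $\abs{I(u)}<\ell/k$ for every $u$. Hence some $i\in[\ell]$ belongs to $I(u)$ for at most $\abs F/k$ vertices $u$. Since $G$ is $(1/k)$-sparse, at most $w\abs G/k$ edges leave $B_i$, and so at most $2\abs G/k$ vertices outside $B_i$ have more than $w/2$ neighbours in $B_i$. As $\abs{B_i}\le\abs G/k$, we can take $X=B_i$. This proves Claim~\ref{claim:block}.
\end{subproof}

Start with $F=G$. While $\abs F\ge\abs G/2$, choose $X$ as in Claim~\ref{claim:block}, and delete $X$ and its neighbours from $F$. Each round deletes at most $4\abs G/k$ vertices, so there are at least $k/8$ rounds. The chosen sets are pairwise anticomplete, and the second outcome holds. This proves Lemma~\ref{lem:step}.
\end{proof}

It remains to iterate. A \emph{cograph} is a graph with no induced four-vertex path. We use two standard facts: cographs are closed under disjoint union and complete join, and every cograph $C$ satisfies $\hom(C)\ge\abs C^{1/2}$.

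\begin{proof}[Proof of Lemma~\ref{lem:descend}]
Let $a$ be as in Lemma~\ref{lem:step}. By Theorem~\ref{thm:rodl} there is $b\ge a$ such that every $G\in\G$ has a $(1/64)$-restricted induced subgraph with at least $\abs G/64^b$ vertices. Let $\tau=1/(24b)$. It suffices to prove, by induction on $\abs G$, that every $G\in\G$ has an induced cograph with at least $\abs G^\tau$ vertices. If $\abs G\le64^{4b}$ then $\abs G^\tau\le2$ and this is clear, so assume that $\abs G>64^{4b}$.

Say that an integer $k\ge64$ is \emph{attained} if $G$ has a $(1/k)$-restricted induced subgraph $F$ with $\abs F\ge\abs G/k^b$. Thus $64$ is attained. Suppose that $k$ is attained by $F$, and apply Lemma~\ref{lem:step} to $F$. In the first outcome, $k^2$ is attained, because $a+b\le2b$. In the second, $G$ has a complete or anticomplete $(k^{1/2},\abs G/k^{2b})$-blockade, because $k/8\ge k^{1/2}$. Applying the inductive hypothesis to each block then gives an induced cograph of size at least
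\[k^{1/2}(\abs G/k^{2b})^\tau\ge\abs G^\tau,\]
and we are done.

So we may assume that $64^{2^i}$ is attained for every $i\ge0$. One of these numbers, $k$ say, satisfies $\abs G^{1/(4b)}\le k\le\abs G^{1/(2b)}$. The corresponding subgraph $F$ has $\abs F\ge\abs G^{1/2}\ge k$. Greedy selection in $F$ or its complement gives a clique or stable set of size at least
\[\frac{\abs F}{\abs F/k+1}\ge\frac k2\ge k^{1/2}\ge\abs G^\tau,\]
and this induces a cograph. This proves Lemma~\ref{lem:descend}.
\end{proof}

\section{Towers of lifts}

In this section we prove Lemma~\ref{lem:tower}. A \emph{tower} over $Q$ is a sequence of graphs $G_0=Q,G_1,\ldots,G_m$ in which each $G_{s+1}$ is a lift of $G_s$. Each $G_s$ is isomorphic to an induced subgraph of $G_m$. We call $s$ the \emph{level} of the vertices of $G_s$. The \emph{descendants} of a vertex are the vertex itself, its children, their children, and so on.

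A \emph{selection at level $s$} is a map $\varphi\colon V(Q)\to V(G_s)$ such that $\varphi(i)$ is a descendant of $i$ for each $i$; it is necessarily injective. A selection $\psi$ \emph{extends} $\varphi$ if each $\psi(i)$ is a descendant of $\varphi(i)$. The \emph{value} of $\varphi$ on a pair $\{i,j\}$ of distinct vertices of $Q$ is ``adjacent'' or ``nonadjacent'', according to the adjacency of $\varphi(i),\varphi(j)$. If $s<m$, the pair is \emph{steady} in $\varphi$ if all four pairs $\varphi(i)\alpha,\varphi(j)\beta$, for $\alpha,\beta\in\{0,1\}$, have the same adjacency as $\varphi(i),\varphi(j)$.

To \emph{pad} a vertex or a selection up to a higher level is to pass repeatedly to the child $x0$. By the definition of a lift, the adjacency of two vertices is unchanged if one of them is padded and the other is replaced by any descendant at the same new level. This has the following consequence.
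\begin{quote}
$(*)$ Let $\varphi$ be a selection, let $i\ne j$, and let $x,y$ be descendants of $\varphi(i),\varphi(j)$ at a common level. Send $i$ to $x$, send $j$ to $y$, and pad all other vertices of $\varphi$. The resulting selection extends $\varphi$, and has the same value as $\varphi$ on every pair other than $\{i,j\}$.
\end{quote}

The next lemma sorts the pairs into those that can be made steady simultaneously and those whose values can be changed at will.

\begin{lemma}\label{lem:sort}
Let $G_0,\ldots,G_m$ be a tower over $Q$, let $P$ be a set of $p$ pairs of vertices of $Q$, and let $\varphi$ be a selection at level $s\le m-2^p$. Then there is $\Phi\subseteq P$ such that:
\begin{enumerate}[label=\upshape(\roman*)]
\item some selection $\psi$, at a level less than $s+2^p$, extends $\varphi$, has the same values as $\varphi$, and has every pair in $P\setminus\Phi$ steady; and
\item for every $\Psi\subseteq\Phi$, some selection at level $s+2^p$ extends $\varphi$ and differs in value from $\varphi$ on exactly the pairs in $\Psi$.
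\end{enumerate}
\end{lemma}

\begin{proof}
We use induction on $p$. If $p=0$, take $\Phi=\emptyset$ and $\psi=\varphi$, and pad $\varphi$ once for (ii). Now let $p\ge1$, let $e=\{i,j\}\in P$, and let $T=2^{p-1}$.

Let $x,y$ be descendants of $\varphi(i),\varphi(j)$ at level $s+T$. Call $(x,y)$ \emph{frozen} if, at every level from $s+T$ to $s+2T$ inclusive, every descendant of $x$ and every descendant of $y$ have the same adjacency as $\varphi(i),\varphi(j)$.

Suppose first that there is a frozen pair $(x,y)$. By $(*)$, there is a selection $\varphi'$ at level $s+T$ that extends $\varphi$, sends $i,j$ to $x,y$, and has the same values as $\varphi$. Apply the inductive hypothesis to $P\setminus\{e\}$ and $\varphi'$, obtaining $\Phi$ and $\psi$. The level of $\psi$ is at least $s+T$ and less than $s+2T$. As $(x,y)$ is frozen, $e$ is steady in $\psi$. So (i) holds, and (ii) is inherited directly.

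Now suppose that no pair is frozen. Apply the inductive hypothesis to $P\setminus\{e\}$ and $\varphi$, obtaining $\Phi_0$ and $\psi$, and let $\Phi=\Phi_0\cup\{e\}$. Then (i) holds. For (ii), let $\Psi\subseteq\Phi$. There is a selection $\chi$ at level $s+T$ that extends $\varphi$ and differs from it on exactly the pairs in $\Psi\setminus\{e\}$. If $e\notin\Psi$, pad $\chi$ to level $s+2T$. If $e\in\Psi$, we use that $(\chi(i),\chi(j))$ is not frozen. These two vertices have descendants $x',y'$, at a common level at most $s+2T$, whose adjacency differs from that of $\varphi(i),\varphi(j)$. By padding, we may take that level to be $s+2T$. Applying $(*)$ to $\chi$ and $x',y'$ gives the required selection. This proves Lemma~\ref{lem:sort}.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:tower}]
Let $Q$ be given by Lemma~\ref{lem:ramsey} with $R=H\setminus v$ and $r=\abs H$. Let $P$ be the set of all pairs of vertices of $Q$, and let $m=2^{\abs P}$. Let $\G$ be a hereditary class of $H$-free graphs, and suppose that some member of $\G^{(m)}$ contains a copy of $Q$. Then $Q\in\G^{(m)}$, so there is a tower $G_0,\ldots,G_m$ over $Q$ with $G_s\in\G^{(m-s)}$ for each $s$. In particular every $G_s$ is $H$-free.

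Apply Lemma~\ref{lem:sort} to $P$ and the identity selection at level $0$, obtaining $\Phi$ and $\psi$. Regard $\Phi$ as a graph on $V(Q)$. By the choice of $Q$, there are two cases.

Suppose that $\Phi$ has a clique $K$ of size $\abs H$. Identify $K$ with $V(H)$ in any way, and let $\Psi$ be the set of pairs in $K$ on which $Q$ and $H$ differ. The selection given by (ii) restricts on $K$ to a copy of $H$ in $G_m$, a contradiction.

Otherwise, some copy of $H\setminus v$ in $Q$ has a vertex set $K$ that is stable in $\Phi$; identify $K$ with $V(H\setminus v)$ by this copy. Let $t<m$ be the level of $\psi$. By (i), $\psi$ restricts on $K$ to a copy of $H\setminus v$ in $G_t$, and every pair in $K$ is steady in $\psi$. So any choice of one child of $\psi(i)$, for each $i\in K$, gives a copy of $H\setminus v$ in $G_{t+1}$. The apex $u$ of $G_{t+1}$ distinguishes the two children of each $\psi(i)$. Choose the child adjacent to $u$ if $iv\in E(H)$, and the other child if not. These vertices and $u$ induce a copy of $H$ in $G_{t+1}$, again a contradiction. This proves Lemma~\ref{lem:tower}.
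\end{proof}

\section{Deducing Theorems~\ref{thm:chain} and~\ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
We prove by induction on $\abs H$ that every weakly nice hereditary class $\G$ of $H$-free graphs has the \erh{} property. If $\abs H\le2$, every $H$-free graph is complete or edgeless. So let $\abs H\ge3$, choose $v\in V(H)$, and let $Q,m$ be as in Lemma~\ref{lem:tower}.

Every subclass of a weakly nice class is weakly nice. So by the inductive hypothesis, the $(H\setminus v)$-free members of $\G$ form a class with the \erh{} property. By repeated use of Lemma~\ref{lem:aps}, so do the $Q$-free members of $\G$. Hence $\G^{(m)}$ has the \erh{} property, by Lemma~\ref{lem:tower}.

Each $\G^{(s)}$ is a hereditary subclass of $\G$, and is therefore proper and weakly nice. Applying Lemma~\ref{lem:descend} to $\G^{(m-1)},\G^{(m-2)},\ldots,\G^{(0)}$ in turn, we find that $\G$ has the \erh{} property. This proves Theorem~\ref{thm:main}.
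\end{proof}

Theorem~\ref{thm:chain} follows at once from Lemma~\ref{lem:nice} and Theorem~\ref{thm:main}.

\begin{proof}[Proof of Corollary~\ref{cor:equiv}]
Weak niceness implies the \erh{} property by Theorem~\ref{thm:main}. Buci\'c, Fox and Pham~\cite{bfp} proved that every graph with the \erh{} property has the polynomial R\"odl property.

The remaining implication was observed in~\cite{nss7}. Suppose that $H$ has the polynomial R\"odl property with constant $d$. Let $k\ge2$, and let $G$ be $H$-free with $\abs G\ge k^{3d+2}$. Take a $k^{-3}$-restricted induced subgraph $F$ with $\abs F\ge\abs G/k^{3d}$. Any $k$ disjoint subsets of $V(F)$ of size $\floor{\abs F/k}\ge\abs F/k^2$ form a weakly $(1/k)$-pure $(k,\abs G/k^{3d+2})$-blockade. So $H$ is weakly nice.

The statement about chains now follows from Lemma~\ref{lem:nice}. This proves Corollary~\ref{cor:equiv}.
\end{proof}

Finally, we note that classes of bounded VC-dimension are weakly nice, by the regularity lemmas of~\cite{ls,fps}. So Theorem~\ref{thm:main} also contains the theorem of Nguyen, Scott and Seymour~\cite{nss6} that these classes have the \erh{} property.

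\end{document}
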